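\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\im}{\mathsf{i}}
\newcommand{\sfp}{\mathsf{p}}
\newcommand{\sfr}{\mathsf{r}}
\newcommand{\sfm}{\mathsf{m}}
\newcommand{\sfn}{\mathsf{n}}
\newcommand{\sfd}{\mathsf{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}

\title[Wanderer line ensembles for general $\beta$]{Wanderer line ensembles for general $\beta$ and the local limits of Dyson Brownian motion}
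\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the local scaling limits of Dyson Brownian motion for every $\beta>0$, with no assumption on the initial condition, the time or the location. On the natural local scale, every subsequential limit is either the $\mathrm{Sine}_\beta$ process or a section of a line ensemble from an infinite-parameter family, which we construct. The family contains the Airy$_\beta$ line ensemble, a Pearcey$_\beta$ line ensemble, and general $\beta$ versions of the Airy wanderer line ensembles with any number of wanderers on one side. We give a necessary and sufficient condition for Airy$_\beta$ or Pearcey$_\beta$ statistics, and find the long-time behavior of the wanderer ensembles. We also prove that, up to affine shifts, wanderer ensembles are the only extremal infinite Dyson Brownian motions that exist for all real times and have a top curve.
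\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}\label{S1}

\subsection{Preface}
The Airy line ensemble \cite{CH} is the expected edge limit of a large class of random interfaces and random matrices. When such a model carries critically tuned inhomogeneities, or {\em spikes}, the limit is deformed \cite{BBP,BP,AFM}. The deformed objects are the {\em Airy wanderer line ensembles} $\mathcal A^{a,b,c}$, constructed with infinitely many parameters by Dimitrov \cite{D1,D2}. Clay, Dimitrov, Ding and Fu \cite{CDDF} showed that at large times they break up into finite Dyson Brownian motions and, if there are finitely many wanderers, one Airy line ensemble. These works use determinantal formulas. Behind them are two expectations that go beyond formulas. One is that wanderer ensembles are universal limits of inhomogeneous models. The other, raised in \cite[Section 1.2]{AH}, is that they and their limits exhaust the possibilities.

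We take up both questions for {\em Dyson Brownian motion} with an arbitrary parameter $\beta>0$,
\begin{equation}\label{DBM}
d\lambda_i=\sigma\, dB_i+\sum_{j\ne i}\frac{dt}{\lambda_i-\lambda_j},\qquad \lambda_i(0)=b_i,\qquad \sigma=\sqrt{2/\beta}.
\end{equation}
For any $b_1\ge\dots\ge b_n$ this system has a unique ordered strong solution, and each $|\lambda_i-\lambda_j|^{-1}$ is locally integrable in time \cite{CL}. The initial condition plays the role of the inhomogeneity.

Local universality for (\ref{DBM}) has been proved in the bulk \cite{BEYY,LSY} and at the edge \cite{LY,AdH} for sufficiently regular initial data, and at cusps for $\beta=1,2$ \cite{TW,CEKS,NV}. The Airy$_\beta$ line ensemble was constructed in \cite{Lan} for $\beta\ge1$ and in \cite{GXZ,HZ} for all $\beta$. At a fixed time, Bloemendal and Vir\'ag treated one critical spike for all $\beta$ \cite{BV1} and finitely many for $\beta=1,2,4$ \cite{BV2}; see \cite{BWZ,LS} for recent work on critical spikes. To our knowledge, neither wanderer line ensembles nor a Pearcey process have been constructed for general $\beta$.

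We attach a line ensemble $\X^f$ to each function $f$ in an explicit class, and prove the following.

\smallskip
\noindent{\bf I. Continuity.} The law of $\X^f$ is continuous in $f$, and finite Dyson Brownian motions are dense in the family (Theorems \ref{TFlow} and \ref{TLine}).

\smallskip
\noindent{\bf II. Completeness.} Every local limit of (\ref{DBM}) is $\mathrm{Sine}_\beta$ or comes from some $\X^f$ (Theorem \ref{TAll}).

\smallskip
\noindent{\bf III. Edges and cusps.} The limits of the top particles are exactly the wanderer ensembles. Airy$_\beta$ and Pearcey$_\beta$ statistics appear if and only if no single initial particle has a non-negligible influence (Theorem \ref{TEdge}).

\smallskip
\noindent{\bf IV. Classification.} An infinite Dyson Brownian motion that exists for all real times and has a top curve is a mixture of affinely shifted wanderer ensembles (Theorem \ref{TEternal}).

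\smallskip
Two limits of scope should be noted. Our wanderers come from time $-\infty$, or from $+\infty$ after reflection. Ensembles with wanderers at both ends do not arise from (\ref{DBM}), and we do not construct them. Also, statement IV concerns the Markov evolution. It is not a classification of Gibbs measures.

\subsection{Profiles and Dyson flows}
We fix $\beta>0$ throughout, and write $\HH$ for the open upper half-plane and $\im=\sqrt{-1}$.

\begin{definition}\label{DProfile}
A {\em finite profile} is a function
\begin{equation}\label{Finite}
f(z)=c+\kappa z+\sum_{j=1}^n\frac1{z-b_j},\qquad n\ge0,\quad c,\kappa,b_j\in\R .
\end{equation}
A {\em profile} is a locally uniform limit on $\HH$ of finite profiles. We denote the two sets by $\cP_0\subset\cP$, with the topology of locally uniform convergence. We put
$$\kappa(f)=\sup_{z\in\HH}\frac{\Im f(z)}{\Im z}\in(-\infty,\infty].$$
This is a lower semicontinuous function of $f$, equal to $\kappa$ for (\ref{Finite}).
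\end{definition}

By Lemma \ref{LProfile} below, the profiles are exactly the real translates of the meromorphic functions
\begin{equation}\label{General}
c_0+c_1z+\gamma z^2-\delta z^3-\sum_j\frac{a_j^4z^3}{1+a_jz},\qquad c_0,c_1,\gamma,a_j\in\R,\quad\delta\ge0,\quad\sum_ja_j^4<\infty .
\end{equation}
Each pole is counted with multiplicity equal to its residue. A {\em mark} is a real number $u$ that is not a pole. Given a mark, we list the poles as $\dots\ge b_0>u>b_1\ge b_2\ge\cdots$, and pad the list with $\pm\infty$ so that it is indexed by $\mathbb Z$. The mark only fixes the labels.

\begin{definition}\label{DFlow}
Let $f$ be as in (\ref{Finite}), and let $\lambda$ solve (\ref{DBM}) started from its poles, with infinite entries held constant. The {\em Dyson flow} from $f$ is defined for $t\ge0$ with $1+\kappa t>0$ by
$$x_i(t)=(1+\kappa t)\,\lambda_i\Big(\frac t{1+\kappa t}\Big)+ct,\qquad f_t(z)=\frac{c+\kappa z}{1+\kappa t}+\sum_i\frac1{z-x_i(t)}.$$
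The {\em line ensemble} of $f$ and its {\em velocity field} are defined for $s\in(-\infty,\kappa)$ by
$$\X^f_i(s)=(\kappa-s)\,\lambda_i\Big(\frac1{\kappa-s}\Big)+c,\qquad Y^f_s(z)=\sum_i\frac1{z-\X^f_i(s)}-\frac{z-c}{\kappa-s}.$$
\end{definition}

If $c=\kappa=0$, then $f_t$ is the Stieltjes transform of (\ref{DBM}). If $\kappa$ is large, then $\X^f$ is a magnified picture of (\ref{DBM}) near time $1/\kappa$ and position $-c/\kappa$.

\subsection{Main results}
Our first two theorems extend Definition \ref{DFlow} to all profiles.

\begin{theorem}\label{TFlow}
To each $f\in\cP$ one can associate a continuous $\cP$-valued process $(f_t)$ with $f_0=f$, defined as long as $1+t\kappa(f)>0$ and agreeing with Definition \ref{DFlow} on $\cP_0$, so that the following holds. If $f^n\to f$ in $\cP$ and $1+T\kappa(f)>0$, then $(f^n_t)\Rightarrow(f_t)$ in $C([0,T],\cP)$.

These processes form a time-homogeneous Markov family. For each $t>0$ we have $\kappa(f_t)=\kappa(f)/(1+t\kappa(f))$ almost surely, where the right side means $1/t$ if $\kappa(f)=\infty$.
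\end{theorem}

\begin{theorem}\label{TLine}
To each marked profile $f$ one can associate continuous random curves $\X_i^f:(-\infty,\kappa(f))\to[-\infty,\infty]$, $i\in\mathbb Z$, and a continuous $\cP$-valued process $Y^f$, agreeing with Definition \ref{DFlow} on $\cP_0$, so that the following holds. If $f^n\to f$ with a common mark, then $(\X^{f^n},Y^{f^n})\Rightarrow(\X^f,Y^f)$, uniformly on compact subsets of $(-\infty,\kappa(f))$ in each coordinate. Moreover, almost surely:
\begin{enumerate}
\item[(a)] $\X^f_i\ge\X^f_{i+1}$, and each curve is real-valued or identically $\pm\infty$. The real points $\X_i^f(s)$ are the poles of $Y_s^f$.
\item[(b)] $\X_i^f(s)/|s|\to b_i$ as $s\to-\infty$.
\item[(c)] If $f\notin\cP_0$, then infinitely many curves are real-valued.
\end{enumerate}
\end{theorem}

\begin{definition}
For $\gamma\ge0$ and $a_1\ge a_2\ge\dots\ge0$ with $\sum a_j^3<\infty$, let
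$$f_{\gamma,a}(z)=\gamma z^2+\sum_j\frac{a_j^3z^2}{1+a_jz},$$
marked at $0$. We call $(\X_i^{f_{\gamma,a}})_{i\ge1}$ the {\em $\beta$-wanderer line ensemble}. Here $\kappa(f_{\gamma,a})$ is infinite if $\gamma>0$, and equals $\sum a_j^2$ otherwise. We call $\X^{-z^3}$ the {\em Pearcey$_\beta$ line ensemble}.
\end{definition}

The ensemble $\X^{z^2}$ is the edge limit of (\ref{DBM}) started from zero, by Theorem \ref{TEdge} below. Up to normalization, it is therefore the parabolic Airy$_\beta$ line ensemble of \cite{GXZ,HZ}. For $\beta=2$ and summable parameters we recover the one-sided ensembles of \cite{D1}.

\begin{proposition}\label{PTwo}
Let $\beta=2$, let $\mathsf b_1\ge\mathsf b_2\ge\dots\ge0$ be summable, and let $f(z)=2^{-3/2}z^2+\sum_j\mathsf b_j/(\sqrt2+\mathsf b_jz)$, marked at $0$. Then $(\sqrt2\,\X_i^f(s)+s^2)_{i\ge1}$ has the law of $\mathcal A^{0,\mathsf b,0}$.
\end{proposition}

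We next describe all local limits. Fix an initial condition $b$, a time $t>0$ and a point $E\in\R$. For $z\in\HH$, let $\omega(z)$ be the unique $w\in\HH$ with $w+t\sum_j(w-b_j)^{-1}=z$. Define $\eta,K>0$ by
\begin{equation}\label{EtaK}
\eta\,\Im\omega(E+\im\eta)=t,\qquad K=\frac t{\eta^2|\omega'(E+\im\eta)|}.
\end{equation}
The left side of the first equation increases from $0$ to $\infty$, so $\eta$ is well defined. It plays the role of the particle spacing at $E$.

\begin{theorem}\label{TAll}
Take any sequence of finite initial conditions, times $t$ and points $E$, and consider the point processes $\{(\lambda_i(t)-E)/\eta\}_i$ in the vague topology.
\begin{enumerate}
\item[(a)] If $K\to\infty$, they converge in law to the $\mathrm{Sine}_\beta$ process of density $1/\pi$.
\item[(b)] If $K$ is bounded, they are tight, and each subsequential limit consists of the real points $\X^f_i(0)$ for some $f\in\cP$ with $f(\im)=\im$. Every such $f$ occurs.
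\end{enumerate}
\end{theorem}

At edges and cusps the limit can be read off explicitly. For $u\in\R\setminus\{b_j\}$ and $\ell>0$, put
\begin{equation}\label{EdgeScale}
a_j=\frac\ell{u-b_j},\qquad\kappa=\sum_ja_j^2,\qquad \mathcal L_i(s)=\frac{\kappa-s}\ell\Big(\lambda_i\Big(\frac{\ell^2}{\kappa-s}\Big)-u\Big)-\sum_ja_j,
\end{equation}
with labels given by the mark $u$. Then $\mathcal L_i(0)=\ell(\lambda_i(t)-E)/t$, where $1/t=\sum(u-b_j)^{-2}$ and $E=u+t\sum(u-b_j)^{-1}$. As $u$ varies, $(t,E)$ runs through all edges and cusps of the free convolution flow started from $b$, see \cite{Bia}.

\begin{theorem}\label{TEdge}
Take any sequence of nonempty finite initial conditions and points $u$.
\begin{enumerate}
\item[(a)] Suppose $u>\max_jb_j$, and choose $\ell$ so that $\sum a_j^3=1$. Then $\mathcal L$ converges in law on $(-\infty,1)$ if and only if each $a_j$ has a limit $a_j^*$. The limit is the $\beta$-wanderer line ensemble with parameters $a^*$ and $\gamma=1-\sum(a_j^*)^3$. In particular, $\mathcal L\Rightarrow\X^{z^2}$ if and only if $a_1\to0$.
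\item[(b)] For general $u$, choose $\ell$ so that $|\sum a_j^3|+\sum a_j^4=1$. Each subsequence has a further one along which $\mathcal L\Rightarrow\X^f$ for some $f$ with $\kappa(f)>0$. All these limits have the form $\X^{\gamma z^2-\delta z^3}$ if and only if $\max_j|a_j|\to0$. If this holds and $\sum a_j^3\to0$, then $\mathcal L\Rightarrow\X^{-z^3}$.
\end{enumerate}
\end{theorem}

\begin{remark}
Up to reflection and the affine maps (\ref{Affine}), $\X^{\gamma z^2-\delta z^3}$ is Airy$_\beta$ if $\delta=0$ and Pearcey$_\beta$ if $\delta>0$. Theorem \ref{TLine} also contains the critical Baik--Ben Arous--P\'ech\'e transition for every rank and every $\beta$. Start $m$ particles at $0$, and finitely many others at the points $\sqrt m+p_jm^{1/6}$. Then $m^{1/6}(\lambda_i(1)-2\sqrt m)=\X_i^{f^m}(0)$ in law, where
$$f^m(z)=\frac{z^2}{1+m^{-1/3}z}+\sum_j\frac1{z-p_j}\longrightarrow z^2+\sum_j\frac1{z-p_j}.$$
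\end{remark}

The two main theorems of \cite{CDDF}, for one-sided parameters, hold for every $\beta$.

\begin{corollary}\label{CLong}
Let $f(z)=z^2+\sum_{j=1}^J(z-b_j)^{-1}$, where $J\le\infty$, $b_1\ge b_2\ge\cdots$ and $\sum(1+|b_j|)^{-1}<\infty$. Place the mark above all poles, and put $\mathcal A_i^f(s)=\X_i^f(s)+s^2/4$. Let $T\to\infty$.
\begin{enumerate}
\item[(a)] Suppose that $b_j=b$ exactly for $k<j\le k+m$. Then the curves $T^{-1/2}(\X^f_{k+i}(-Tr)-bTr)$, $1\le i\le m$, converge in law, locally uniformly in $r>0$, to (\ref{DBM}) with $m$ particles started from zero.
\item[(b)] We have $(\mathcal A^f_i(\cdot+T))_{i\ge1}\Rightarrow\mathcal A^{z^2}$. If $J<\infty$, then also $(\mathcal A^f_{J+i}(\cdot-T))_{i\ge1}\Rightarrow\mathcal A^{z^2}$.
\end{enumerate}
\end{corollary}

An {\em eternal Dyson flow} is a continuous $\cP$-valued Markov process $(Y_s)_{s\in\R}$ with the transition laws of Theorem \ref{TFlow}. In particular, $\kappa(Y_s)\ge0$.

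\begin{theorem}\label{TEternal}
Let $Y$ be an eternal Dyson flow such that, for each $s$, $Y_s$ almost surely has a largest pole. Then $Y$ is, in a unique way, a mixture of the processes $Y^f$ with
\begin{equation}\label{Extreme}
f(z)=E+f_{\gamma,a}(z-v),\qquad E,v\in\R,\qquad \gamma>0\ \text{ or }\ \textstyle\sum_ja_j^2=\infty .
\end{equation}
Conversely, each such $Y^f$ is an eternal Dyson flow with a largest pole. Its poles are $E-vs+\X_i^{f_{\gamma,a}}(s)$.
\end{theorem}

The characterization of Airy$_\beta$ in \cite{HZ} assumes quantitative Airy-type asymptotics. No asymptotics are assumed here.

\subsection{Key ideas and paper outline}
The first idea is to treat the scaling constants $c,\kappa$, which diverge in every interesting limit, as part of the state. The resulting space $\cP$ is locally compact, so universality becomes continuity in the initial state, and completeness becomes compactness. The odd functions in (\ref{General}) appear, as logarithmic derivatives, in Newman's work on Fourier transforms with real zeros \cite{New}, which can be viewed as a counterpart at $\beta=\infty$. Enlarging the state space by parameters at infinity follows \cite{OV,AM}. Infinite Dyson Brownian motions from restricted classes of configurations were constructed in \cite{KT,Tsai}. Section \ref{S2} collects the facts about $\cP$ that we need.

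Section \ref{S3} proves a local law that needs no regularity of the initial data. We use the method of characteristics \cite{HL}, in the random form of \cite{vSW}.

The main estimate is in Section \ref{S4}. As in \cite{BEYY,Lan,HZ}, we drive two systems by the same Brownian motions. The maximum of the two is a subsolution and the minimum is a supersolution, as in the $L^1$ theory of conservation laws. This gives a closed inequality for the distance between their counting functions, weighted by a Poisson kernel. It is a nonlinear relative of Bourgade's advection equation \cite{Bou}. A cutoff absorbs all distant particles, together with the diverging constants, into one error term that the local law controls.

In Section \ref{S5} we deduce Theorems \ref{TFlow} and \ref{TLine} by Gronwall's lemma. The inequality also contains a dissipative term, which gives the bulk limit in Section \ref{S6}. The other limit theorems are proved there as well, and Theorem \ref{TEternal} is proved in Section \ref{S7}.

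\section{Profiles and finite flows}\label{S2}

This section gathers the deterministic estimates and the basic stochastic identities. Constants $C,c>0$ may change from line to line.

A {\em Pick function} is an analytic $h$ on $\HH$ with $\Im h\ge0$. It has the form $c_0+\alpha z+\int(\frac1{u-z}-\frac u{1+u^2})\mu(du)$, with linear coefficient $\alpha=\inf\Im h/\Im z=\lim_{y\to\infty}h(\im y)/(\im y)$. Moreover,
\begin{equation}\label{Pick}
|h'(z)|\le\Im h(z)/\Im z,\qquad y\mapsto y\Im h(u+\im y)\ \text{ is nondecreasing},
\end{equation}
and if $h$ maps into $\HH$, it does not increase hyperbolic distances. The set $\HH_R=\{z:1+|z|^2\le R\Im z\}$ is a hyperbolic disc about $\im$. It is convex, and on it $R^{-1}\le\Im z\le|z|\le R$.

\subsection{The space of profiles}
Let $\|f\|=|f(\im)|+|f'(\im)|$, and let $\mu_f$ be the counting measure of the poles of $f$. For $f\in\cP_0$ let $S(f)=\int(1+b^2)^{-1}\mu_f(db)=\kappa(f)-\Im f(\im)$.

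\begin{lemma}\label{LProfile}
The profiles are the real translates of the functions (\ref{General}). The sets $\{\|f\|\le M\}$ are compact, and $f\mapsto\mu_f$ is vaguely continuous. For $z\in\HH$ and $0<\varepsilon\le1\le R$,
\begin{equation}\label{Bounds}
\begin{gathered}
\int\frac{\mu_f(db)}{(1+b^2)^2}\le C\|f\|,\qquad|f(z)|\le C\|f\|\frac{(1+|z|)^4}{\Im z},\\
\int_{-R}^R\int_0^\varepsilon|f(u+\im y)|\,dy\,du\le C\|f\|R^5\varepsilon^{1/2}.
\end{gathered}
\end{equation}
\end{lemma}
\begin{proof}
A finite profile can be written as
\begin{equation}\label{Rep}
f(z)=Q(z)+(1+z^2)^2\int\frac{\mu_f(db)}{(z-b)(1+b^2)^2},
\end{equation}
where $Q$ is a real cubic with leading coefficient $Q_3=-\int(1+b^2)^{-2}d\mu_f$. Since $Q$ agrees with $f$ to first order at $\im$, its coefficients are $O(\|f\|)$. Along a sequence of bounded norm, we may therefore assume that $Q$ converges and that $\mu_f$ converges vaguely to an integer-valued measure. As $(z-b)^{-1}\to0$ for $|b|\to\infty$, the right side of (\ref{Rep}) then converges locally uniformly. Hence every profile has the form (\ref{Rep}) with $\int(1+b^2)^{-2}d\mu_f\le-Q_3$. The same argument gives compactness and vague continuity. The bounds follow from (\ref{Rep}), using $|u+\im y-b|\ge|u-b|^{1/2}y^{1/2}$ for the last one. Expanding about a real point that is not a pole gives (\ref{General}).

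Conversely, $\cP$ is closed under sums and limits, and $a^3z^2/(1+az)\in\cP_0$. Taking $n$ such terms with $na^3=\gamma$ and letting $n\to\infty$ gives $\gamma z^2$. Taking $n$ terms with parameter $a$ and $n$ with parameter $-a$, where $2na^4=\delta$, gives $-\delta z^3$. So all functions (\ref{General}) are profiles.
\end{proof}

\begin{lemma}\label{LSub}
If $f\in\cP$, $t>0$ and $1+t\kappa(f)>0$, then for each $z\in\HH$ the equation $w+tf(w)=z$ has a unique solution $w=\omega_t(z)\in\HH$. It is a Pick function with linear coefficient $1/(1+t\kappa(f))$.

Suppose that $\cP_0\ni f^n\to f$ and $1+T\kappa(f)>0$. Then $\omega^n_t\to\omega_t$ for $t\in(0,T]$. Uniformly in large $n$, $t\in(0,T]$, $R\ge2$ and $|u|\le R$,
\begin{equation}\label{Growth}
\omega_t^n(\HH_R)\subset\HH_{CR},\qquad R\,\Im\omega^n_t(u+\im R)\ge cR^{2/3}.
\end{equation}
\end{lemma}
\begin{proof}
If $f$ is finite with $d$ distinct poles, the equation has $d+1$ roots, none of them real. For $z=\im y$ with $y$ large, $d$ roots lie just below the poles and one is near $z/(1+t\kappa)$. By continuity, exactly one root lies in $\HH$ for every $z\in\HH$.

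Now choose $w_0$ with $w_0+Tf(w_0)\in\HH$. The points $w_0+tf^n(w_0)$, $t\le T$, stay in a compact subset of $\HH$ for large $n$, and $\omega^n_t$ maps them to $w_0$. This gives the first part of (\ref{Growth}). Every subsequential limit of $\omega_t^n$ maps into $\HH$ and is a two-sided inverse of $w+tf(w)$, restricted to the preimage of $\HH$. This proves existence, uniqueness and convergence. The linear coefficient is $\inf\Im\omega_t(z)/\Im z=1/(1+t\kappa(f))$.

For a finite profile, $\Im f(w)/\Im w$ increases with $\Im w$. Comparing with $\Re w+\im(1+|w|)$ and using (\ref{Bounds}), we get $\Im f^n(w)\le C(1+|w|)^2\Im w$. Let $g(y)=y\Im\omega_t^n(\im y)$. By (\ref{Pick}), $|\omega^n_t(\im y)|\le C+g(y)$ for $y\ge1$. The imaginary part of the equation now gives $y^2\le Cg(y)(1+g(y))^2$, so $g(y)\ge cy^{2/3}$. Harnack's inequality finishes the proof.
\end{proof}

For $F,\tilde F\in\cP_0$ put $h=F-\tilde F$, and define the {\em height function}
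$$\Theta(u)=\frac1\pi\Im\int_\im^uh(z)\,dz,\qquad u\in\R,$$
integrating through $\HH$. It is a step function with $d\Theta=\mu_{\tilde F}-\mu_F$. For $R\ge2$ and $|u|\le R$, let $\Gamma_{u,R}$ be the polygonal path through $\im$, $\im R$, $u+\im R$ and $u+\im R^{-10}$. It lies in $\HH_{3R^{12}}$, and $\int_{\Gamma_{u,R}}|dz|/\Im z\le C\log R$. With $M=\|F\|+\|\tilde F\|$, we have
\begin{equation}\label{Height}
\begin{gathered}
\int_{-R}^R|\Theta|\le CM+\int_{-R}^R\int_{\Gamma_{u,R}}|h(z)||dz|\,du,\\
|\Theta(u)|\le CM+C\big(S(F)+S(\tilde F)\big)(1+u^2).
\end{gathered}
\end{equation}
The first bound follows from the last one in (\ref{Bounds}). The second follows from the first with $R=2$, by counting jumps. The last bound in (\ref{Bounds}) also shows that $\int_{-R}^R|\Theta|\to0$ if $F$ and $\tilde F$ tend to the same profile.

\subsection{Finite flows}
If $F\in\cP_0$ has a pole of multiplicity one at $p$, let $\sfd_F(p)=\lim_{z\to p}(F(z)-\frac1{z-p})$. Let $V_t$ be the affine part of $f_t$. By It\^o's formula, a finite Dyson flow is the solution of
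\begin{equation}\label{SDE}
dx_i=\sfd_{f_t}(x_i)\,dt+\sigma\,dB_i,\qquad\partial_tV_t=-V_tV_t',
\end{equation}
for new independent Brownian motions $B_i$. Note that $\kappa(f_t)<1/t$. Consequently
$$W_t(z)=z-tf_t(z)$$
is a Pick function, and $S(f_t)\le1/t+\|f_t\|$.

Put $\nu=1/\beta-1/2$. Let $F\in\cP_0$ have affine part $V$ and poles $p_1>\dots>p_n$. Symmetrizing the double sum gives
\begin{equation}\label{Gen}
\sum_i\Big[\frac{\sfd_F(p_i)}{p_i-z}-\frac1{\beta(p_i-z)^2}\Big]=-\frac{F(z)^2}2+\nu F'(z)+\frac{V(z)^2}2+(n-\nu)V'.
\end{equation}
For $F=f_t$ the left side is the drift of $\sum_i\log(x_i-z)$. Differentiating in $z$, we obtain
\begin{equation}\label{Burgers}
df_t(z)=(-f_tf_t'+\nu f_t'')(z)\,dt+\sigma\sum_i\frac{dB_i}{(z-x_i)^2}.
\end{equation}

We will use two symmetries. First, Brownian scaling shows that if $\hat f(z)=\ell\big(f(u+\ell z)-s_0(u+\ell z)-E\big)$, then with corresponding marks
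\begin{equation}\label{Affine}
\X^{\hat f}(s)\overset d=\ell\big(\X^f(s_0+s/\ell^2)-E+us/\ell^2\big)
\end{equation}
as processes. Likewise $Y_s^{f-s_0z}=Y^f_{s+s_0}$. Second, put $\Pi_tg(z)=(g(z/t)+z)/t$. Then
\begin{equation}\label{Invert}
x_i(t)=t\,\X^f_i(-1/t),\qquad f_t=\Pi_tY^f_{-1/t}.
\end{equation}
The same change of variables in (\ref{SDE}) shows that a process $Y_s$, on an interval of negative times, is a finite Dyson flow if and only if $\Pi_tY_{-1/t}$ is one. In particular, $Y^f$ is a Dyson flow.

\section{A local law}\label{S3}

In this section, an event holds {\em with high probability} if its probability is $1-O(R^{-A})$ for every $A$, uniformly in the data. We always take $R$ large.

\begin{lemma}\label{LShort}
There is $p$ such that, if $f\in\cP_0$ and $\|f\|\le R$, then with high probability $\|f_t\|\le2R$ and $|f_t(z)-f(z)|\le R^{-3}$ for all $t\le R^{-p}$ and $z\in\HH_{4R}$.
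\end{lemma}
\begin{proof}
The flow exists on this interval, as $\kappa(f)\ge-R$. Stop it when $\|f_t\|=2R$. By (\ref{Bounds}), the derivative $f_t'$, the drift in (\ref{Burgers}) and its quadratic variation rate are at most $R^C$ on $\HH_{4R}$. The exponential martingale inequality on a polynomially fine net gives the second bound up to the stopping time. By Cauchy's estimate, the flow is then not stopped.
\end{proof}

\begin{proposition}\label{PLocal}
Fix $\epsilon\in(0,1/10)$. Let $f\in\cP_0$, $\|f\|\le R$, $0<t\le R$ and $1+t\kappa(f)>0$. Put $\sfn(z)=\Im z\,\Im\omega_t(z)/t$. Let $I$ be a vertical segment with $I\cup\omega_t(I)\subset\HH_R$, such that $\sfn\ge R^{3\epsilon}$ at its upper end. Then for each $z\in I$, with high probability,
$$|f_t(z)-f(\omega_t(z))|\le\frac{R^{4\epsilon}}{\Im z}\qquad\text{and}\qquad\sup_{r\le t}\|f_r\|\le R^C .$$
\end{proposition}
\begin{proof}
Write $\Lambda=R^\epsilon$, and note that $W_t-\omega_t=t(f\circ\omega_t-f_t)$. Steps 1 and 2 treat points with $\sfn(z)\ge\Lambda^3$, and Step 3 treats the others.

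\step1 Let $w=\omega_t(z)$, $Z_r=w+rf(w)$, $y_r=\Im Z_r$ and $\bar q_r=r/y_r$. Then $Z_r\in\HH_R$ for $r\le t$, and
$$Z_t=z,\qquad\sfn(z)=\frac{y_0}{\bar q_t},\qquad\frac d{dr}\log\bar q_r=\frac{y_0}{ry_r}.$$
Let $z_r$ solve $\dot z_r=m_r:=f_r(z_r)$ with $z_0=w$, until the first time $\tau$ at which $|z_r-Z_r|=y_r/2$. Put $w_r=W_r(z_r)=z_r-rm_r$. By (\ref{Burgers}),
$$dw_r=-r\nu f_r''(z_r)\,dr-r\sigma\sum_i\frac{dB_i}{(z_r-x_i)^2}.$$
Let $q_r=r/\Im z_r$ and $U_r=\sum_i|z_r-x_i|^{-2}$. We have $\frac d{dr}\log\Im z_r=\kappa(f_r)-U_r\le1/r-U_r$, and so $\dot q\ge qU$. Hence the drift of $w_r$ is at most $2|\nu|qU\le2|\nu|\dot q$, and its quadratic variation rate is at most $\sigma^2q^2U\le\sigma^2q\dot q$. Before $\tau$ we have $q\le2\bar q$. Therefore, for each fixed $r$,
\begin{equation}\label{wBound}
\pr\Big(\sup_{r'\le r\wedge\tau}|w_{r'}-w|>\Lambda\bar q_r/2\Big)\le Ce^{-c\Lambda^2}.
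\end{equation}

\step2 Let $t_0=\min(t,R^{-p'})$, with $p'$ a large constant. By Lemma \ref{LShort} and (\ref{Bounds}), with high probability $\tau>t_0$ and $|m_r-f(w)|\le R^{-2}$ for $r\le t_0$. Since $\bar q_t/\bar q_{t_0}\le R^C$, we can apply (\ref{wBound}) at $O(\log R)$ times to obtain $|w_r-w|\le\Lambda\bar q_r$ on $[t_0,t\wedge\tau]$. Now
$$\frac d{dr}\,\frac{z_r-Z_r}r=\frac{w-w_r}{r^2},$$
and hence on this interval
$$\frac{|z_r-Z_r|}r\le R^{-2}+\Lambda\int_{t_0}^r\frac{dr'}{r'y_{r'}}=R^{-2}+\frac\Lambda{y_0}\log\frac{\bar q_r}{\bar q_{t_0}}\le\frac{\Lambda^2}{y_0}.$$
Thus both $|z_r-Z_r|/y_r$ and $|w_r-w|/y_0$ are at most $\Lambda^2/\sfn(z)\le1/\Lambda$. In particular $\tau>t$. As $W_t(z_t)=w_t$ and $W_t$ does not increase hyperbolic distances,
\begin{equation}\label{Good}
|W_t(z)-w|\le C\Lambda^2y_0/\sfn(z)=C\Lambda^2t/\Im z .
\end{equation}
For $r\in[t_0,t]$ the Pick function $W_r$ sends a point of $\HH_{CR}$ into $\HH_{CR}$. So $\|W_r\|\le CR^2$, which together with Lemma \ref{LShort} gives the bound on $\|f_r\|$.

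\step3 Suppose that $\sfn(z)<\Lambda^3$, and let $z_*\in I$ be the point above $z$ with $\sfn(z_*)=\Lambda^3$. By (\ref{Good}), $\Im W_t(z_*)\le2\Im\omega_t(z_*)$. By (\ref{Pick}), both $|W_t'|$ and $|\omega_t'|$ are at most $2t\Lambda^3/y^2$ at height $y$ below $z_*$. Integrating down to $z$ gives $|W_t(z)-\omega_t(z)|\le C\Lambda^3t/\Im z$.
\end{proof}

\begin{corollary}\label{CTight}
Suppose that $\cP_0\ni f^n\to f$ and $1+T\kappa(f)>0$. Then the flows from $f^n$ are tight in $C([0,T],\cP)$. For each $\epsilon>0$, uniformly in large $n$, $t\in(0,T]$ and $z\in\HH_R$, with high probability
\begin{equation}\label{LL}
|f^n_t(z)-f^n(\omega^n_t(z))|\le R^\epsilon/\Im z .
\end{equation}
\end{corollary}
\begin{proof}
By (\ref{Growth}), Proposition \ref{PLocal} applies to the segment from $z$ to $\Re z+\im R$, with $CR$ in place of $R$. This gives (\ref{LL}) and the tightness of $\sup_{t\le T}\|f^n_t\|$. While the norm is bounded, so are the coefficients in (\ref{Burgers}) for each fixed $z$. Tightness follows from Kolmogorov's criterion and Lemma \ref{LProfile}.
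\end{proof}

\section{A coupling inequality}\label{S4}

Let $f_t$ and $\tilde f_t$ be finite flows. Their particles $x_i$ and $y_i$ are labelled by $\mathbb Z$ in nonincreasing order, and padded with $\pm\infty$. We assume that $x_i$ and $y_i$ are driven by the same $B_i$. The numbers of particles and the affine parts may differ. Let $h=f_t-\tilde f_t$, let $\Theta$ be its height function, and put
$$\Delta(u)=\sum_i\big({\bf 1}\{u<x_i\}-{\bf 1}\{u<y_i\}\big).$$
For each $u$, the nonzero terms have the same sign. The difference $\Delta-\Theta$ is constant in $u$, and shifting the labels of $y$ changes it by an arbitrary integer.

Fix $L\ge2$ and $\alpha\in\{0,1\}$, and let $\eta=\eta_t\in[1,L/2]$ satisfy $\dot\eta=-\alpha$. Define
$$\sfp(u)=\frac\eta{\eta^2+u^2},\qquad\sfr(u)=\frac1{L^2+u^2},\qquad\psi=\sfp-\eta\sfr=(L^2-\eta^2)\,\sfp\,\sfr,$$
$$D=\int|\Delta|\psi,\qquad\sfm=\int\Delta\psi,\qquad\Sigma_k=\sum_i\big(\sfp(x_i)^k+\sfp(y_i)^k\big),\qquad\mathcal E=|h(\im L)|+L^2\int|\Delta|\sfr^2 .$$
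Since $\pi/2\le\int\psi\le\pi$, we have $|\Delta-\Theta|\le D+\int|\Theta|\psi$. Therefore
\begin{equation}\label{EBound}
\mathcal E\le|h(\im L)|+L^2\int|\Theta|\sfr^2+\frac CL\Big(D+\int|\Theta|\psi\Big).
\end{equation}

\begin{proposition}\label{PCouple}
Let $\bar f=(f_t+\tilde f_t)/2$. There is $C=C(\beta)$ such that, with
$$\mathcal R=C\Big(\frac{|\bar f(\im\eta)+\im\alpha|}\eta+\frac1{\eta^2}\Big)D+C(\Sigma_1+\alpha)\mathcal E,$$
we have
\begin{equation}\label{Main}
dD\le\Big(\mathcal R-\frac{\Sigma_2}4\,(D-|\sfm|)\Big)dt+dN,\qquad|d\sfm-dN'|\le\mathcal R\,dt .
\end{equation}
Here $N,N'$ are martingales and $d\langle N'\rangle\le CD^2\eta^{-2}dt$. If each $y_i$ has an additional bounded drift $v_i$, then $d\sfm$ gains the term $-\sum\psi(y_i)v_i\,dt$, and the bound on $dD$ gains $\sum\psi(y_i)|v_i|\,dt$.
\end{proposition}
\begin{proof}
We split the proof into three steps.

\step1 We first rewrite the drift so that distant particles have little effect. Let
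$$k(z,v)=\frac{(L^2+z^2)\sfr(v)}{z-v}=\frac1{z-v}+(z+v)\sfr(v),\qquad k(z,\pm\infty)=0 .$$
If $F\in\cP_0$ has distinct poles $p_j$, and $A_F(z)=\Re F(\im L)+\frac zL\Im F(\im L)$, then
\begin{equation}\label{Drift}
F=A_F+\sum_jk(\cdot,p_j),\qquad\sfd_F(p_i)=A_F(p_i)+2p_i\sfr(p_i)+\sum_{j\ne i}k(p_i,p_j).
\end{equation}
The functional $\mathcal I[g]=\Im g(\im\eta)-\frac\eta L\Im g(\im L)$ vanishes on real quadratic polynomials, and sends $(u-z)^{-1}$ to $\psi(u)$. So (\ref{Gen}) gives
\begin{equation}\label{GenPsi}
\sum_i\big[\psi(p_i)\sfd_F(p_i)+\beta^{-1}\psi'(p_i)\big]=\mathcal I\big[-F^2/2+\nu F'\big].
\end{equation}
For real $u\ne v$ we have $\frac{\sfr(v)}{(u-v)^2}+\frac{\sfr'(v)}{u-v}\ge\frac{\sfr(v)}{2(u-v)^2}-2\sfr(v)^2$, and $(u-v)^{-2}\ge\sfp(u)\sfp(v)$. Hence
\begin{equation}\label{Mono}
\psi(u)\,\partial_vk(u,v)\ge\tfrac12\sfp(u)^2\psi(v)-2\sfp(u)L^2\sfr(v)^2 .
\end{equation}
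Direct differentiation also gives, for $|z-\im\eta|\le\eta/2$,
\begin{equation}\label{kBounds}
|\partial_vk(z,v)|\le\frac{C\psi(v)}\eta,\qquad\frac\eta L|\partial_z\partial_vk(\im L,v)|\le\frac{C\psi(v)}{L^2},\qquad\Re\partial_vk(\im\eta,v)-\partial_\eta\psi(v)=2L^2\sfr(v)^2 .
\end{equation}

\step2 Let $x_i^+=x_i\vee y_i$ and $x_i^-=x_i\wedge y_i$. Both sequences are ordered, and $D=\sum_i\int_{x_i^-}^{x_i^+}\psi$. Define finite profiles
$$F^\pm=\tfrac12\big(A_{f_t}+A_{\tilde f_t}\big)+\sum_jk(\cdot,x_j^\pm).$$
If $x_i$ and $y_i$ are both finite, their difference is absolutely continuous. So every finite $x_i^\pm$ has martingale part $\sigma B_i$, and at almost every time its drift is that of the particle with which it coincides. At almost every time there are no collisions within $x$ or within $y$, and hence none within $x^\pm$.

Suppose that $x_i^+=x_i=u$ is finite. No interval $[x_j,x_j^+]$ with $j\ne i$ contains $u$, and the indicators of these intervals sum almost everywhere to the negative part $\Delta^-$. By (\ref{Drift}),
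$$\sfd_{f_t}(u)-\sfd_{F^+}(u)=\tfrac12\big(A_{f_t}-A_{\tilde f_t}\big)(u)-\int\Delta^-(v)\,\partial_vk(u,v)\,dv .$$
We have $\psi|A_{f_t}-A_{\tilde f_t}|\le\sfp\,|h(\im L)|$ on $\R$, and $\int\Delta^\pm\psi\ge(D-|\sfm|)/2$. So (\ref{Mono}) gives
$$\psi(u)\big(\sfd_{f_t}(u)-\sfd_{F^+}(u)\big)\le2\sfp(u)\mathcal E-\tfrac14\sfp(u)^2(D-|\sfm|).$$
The case $x_i^+=y_i$ is the same, with $\Delta^+$ in place of $\Delta^-$. At $u=x_i^-$, the same bound holds for $\psi(u)$ times the amount by which $\sfd_{F^-}(u)$ exceeds the true drift. We sum over $i$ and use It\^o's formula and (\ref{GenPsi}). Since $F^++F^-=2\bar f$, the drift of $D$ is at most
\begin{equation}\label{DDrift}
\mathcal I\big[-\bar fH+\nu H'\big]-\alpha\int|\Delta|\,\partial_\eta\psi+2\Sigma_1\mathcal E-\frac{\Sigma_2}4(D-|\sfm|),
\end{equation}
where $H(z)=F^+(z)-F^-(z)=\int|\Delta(v)|\,\partial_vk(z,v)\,dv$.

\step3 We have $H(\im L)=0$. By (\ref{kBounds}) and Cauchy's estimate, $|H(\im\eta)|\le CD/\eta$ and $|\mathcal I[H']|\le CD/\eta^2$. Writing $-\bar f=\im\alpha-(\bar f+\im\alpha)$, we get
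$$\big|\mathcal I[-\bar fH]-\alpha\Re H(\im\eta)\big|\le C|\bar f(\im\eta)+\im\alpha|\,D/\eta .$$
By the last identity in (\ref{kBounds}), $|\Re H(\im\eta)-\int|\Delta|\partial_\eta\psi|\le2\mathcal E$. This proves the first part of (\ref{Main}).

For $\sfm=\sum_i\int_{y_i}^{x_i}\psi$, repeat the computation with $(x,y,\Delta)$ in place of $(x^+,x^-,|\Delta|)$. The true drifts now differ from $\sfd_{F^\pm}$ only by $\pm\frac12(A_{f_t}-A_{\tilde f_t})$, so all the estimates are two-sided. The martingale part is $dN'=\sigma\sum(\psi(x_i)-\psi(y_i))dB_i$, and $\sum|\psi(x_i)-\psi(y_i)|\le2D/\eta$ because $|\psi'|\le2\psi/\eta$. The statement about additional drifts is immediate from It\^o's formula.
\end{proof}

By (\ref{Drift}) we have $h=A_{f_t}-A_{\tilde f_t}+\int\Delta(v)\,\partial_vk(\cdot,v)\,dv$. So for $\eta=1$ and fixed $z\in\HH$, uniformly in $L$,
\begin{equation}\label{hBound}
|h(z)|\le C_z\big(D+|h(\im L)|\big).
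\end{equation}

\section{Construction of the ensembles}\label{S5}

\subsection{Proof of Theorem \ref{TFlow}}
Let $f^n$ and $\tilde f^n$ be two sequences of finite profiles converging to $f$, and suppose that $1+T\kappa(f)>0$. Both sequences of flows are tight by Corollary \ref{CTight}. In Steps 1 and 2 we couple them so that they are close. We use the notation of Section \ref{S4} with $\eta=1$ and $\alpha=0$. Fix $M>\|f\|$, and let $G_t$ be the event that $\|f^n_t\|$ and $\|\tilde f^n_t\|$ are both at most $M$. Constants may depend on $M$, $T$ and $f$, but not on $t$ or $L$.

\step1 Fix $t\in(0,T]$. On $G_t$ we have $|h|\le R^C$ on $\HH_{3R^{12}}$. By (\ref{LL}) and Lemma \ref{LSub}, for any coupling and any $z$ in this set,
$$\limsup_n\E\big[{\bf 1}_{G_t}|h(z)|\big]\le CR^{1/4}/\Im z .$$
By (\ref{Height}), it follows that $\limsup_n\E[{\bf 1}_{G_t}\int_{-R}^R|\Theta|]\le CR^{3/2}$. On $G_t$ we also have $|\Theta(u)|\le C(1+1/t)(1+u^2)$, uniformly in $n$. We may therefore sum over dyadic scales against any weight that is $O(u^{-4})$. This gives
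\begin{equation}\label{Tails}
\begin{gathered}
\limsup_n\E\Big[{\bf 1}_{G_t}\int_{|u|\ge R}|\Theta|\psi\Big]\le\frac C{\sqrt{1+R}}\qquad(R\ge0),\\
\limsup_n\E\Big[{\bf 1}_{G_t}\Big(|h(\im L)|+L^2\int|\Theta|\sfr^2\Big)\Big]\le\frac C{\sqrt L}.
\end{gathered}
\end{equation}

\step2 Fix a small $t_0>0$. Run the two flows independently until time $t_0$. Then choose the labels so that $|\Delta-\Theta|\le1/2$, and from then on use the same Brownian motions. Since $\Delta$ is integer-valued, $|\Delta|\le2|\Theta|$ at time $t_0$. By tightness, $f^n_{t_0}$ and $\tilde f^n_{t_0}$ tend to $f$ in probability as $n\to\infty$ and then $t_0\to0$. The remark after (\ref{Height}) and the first line of (\ref{Tails}) give
\begin{equation}\label{Start}
\lim_{t_0\to0}\ \sup_L\ \limsup_n\ \E[D_{t_0}\wedge1]=0 .
\end{equation}

Let $\tau$ be the first time $t\ge t_0$ at which $D_t\ge1$ or one of the two norms is at least $M$. On $[t_0,\tau)$ we have $|\bar f(\im)|\le M$ and $\Sigma_1\le2(1/t_0+M)$. We drop the dissipative term in (\ref{Main}) and apply Gronwall's lemma:
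$$\E[D_{t\wedge\tau}\wedge1]\le C\,\E[D_{t_0}\wedge1]+\frac C{t_0}\int_{t_0}^T\E\big[{\bf 1}_{r<\tau}\,\mathcal E_r\big]dr,\qquad t_0\le t\le T .$$
For fixed $L$ the integrand is bounded. By (\ref{EBound}) and (\ref{Tails}), its $\limsup$ in $n$ is at most $CL^{-1/2}$. So the right side vanishes as $n\to\infty$, then $L\to\infty$, then $t_0\to0$.

For $\delta\in(0,1)$, the probability that $D_t>\delta$ is at most $\delta^{-1}\E[D_{t\wedge\tau}\wedge1]$ plus the probability that a norm reaches $M$ by time $T$. The latter is small for large $M$. By (\ref{hBound}) and (\ref{Tails}), we can therefore make $f^n_t(z)-\tilde f^n_t(z)$ as small as we like in probability, for large $n$, at any finite set of pairs $(t,z)$. Hence all subsequential limits of both sequences have the same law. We take this law as the definition of the flow from $f$. Continuity along arbitrary sequences in $\cP$ follows by a diagonal argument.

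\step3 The bound (\ref{LL}) passes to the limit. By the Borel--Cantelli lemma, almost surely
\begin{equation}\label{Infinity}
W_t(\im y)-\omega_t(\im y)=O(y^{-1/2}),\qquad y=2^k\to\infty .
\end{equation}
So $W_t$ has linear coefficient $1/(1+t\kappa(f))$, which is the formula for $\kappa(f_t)$. In particular, $f_t$ lies in the open set of $g$ with $1+(T-t)\kappa(g)>0$. On this set the law of the flow from $g$ on $[0,T-t]$ is continuous in $g$. Hence the Markov property of finite flows passes to the limit. \qed

\subsection{Proof of Theorem \ref{TLine}}
We first show that a particle cannot move too fast.

\begin{lemma}\label{LCross}
For each $M$ there are $c,R_0>0$ with the following property. Consider a finite flow, a label $i$, a stopping time $\tau$ and $R\ge R_0$. On the event $|x_i(\tau)|\le2R$, the conditional probability that $x_i$ moves by $R$ before time $\tau+c/\log R$, while $S(f_t)+|f_t(\im)|\le M$, is at most $2/R$.
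\end{lemma}
\begin{proof}
By reflection it suffices to treat upward moves. Put $a=x_i(\tau)$, $\xi=5R^{-1}\log R$, and
$$\rho(u)=\frac1{1+u^2/R^2},\qquad\Psi(u)=e^{\xi(u-a)},\qquad\phi(u)=\int_{-\infty}^u\rho^2\Psi,\qquad Z=\sum_{j\ge i}\phi(x_j).$$
We have $\sum_j\rho(x_j)\le MR^2$, and $\phi\le C\rho/\xi$ on $(-\infty,a]$. So $Z_\tau\le CR^3$.

We compute the drift of $Z$ from (\ref{Drift}) with $L=R$, in which case $k(u,v)=\rho(v)/(\rho(u)(u-v))$. Particles with labels below $i$ contribute negatively. The pairs $j,l\ge i$ contribute
$$\frac12\sum_{j\ne l}\rho(x_j)\rho(x_l)\frac{\Psi(x_j)-\Psi(x_l)}{x_j-x_l}\le M\xi R^2\sum_{j\ge i}(\rho\Psi)(x_j).$$
Since $|f_t(\im R)|\le CR$, the remaining terms obey the same bound up to a constant. On $[a,a+R]$ we have $\Psi\le C\xi\phi$, and below $a$ we have $\Psi\le1$. So until $x_i$ reaches $a+R$, the drift of $Z$ is at most $C(\log R)^2(Z+R^3)$. Over a time $c/\log R$, the expectation of the stopped process $Z+R^3$ thus grows by a factor of at most $R^{1/2}$. Since $\phi(a+R)\ge R^5$, Markov's inequality finishes the proof.
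\end{proof}

\step1 Consider a path $(f_t)\in C([0,T],\cP)$ and a mark $u_0$ of $f_0$. We can split $[0,T]$ into consecutive closed intervals $I_0,\dots,I_m$, and find points $u_1,\dots,u_m$, so that $u_l$ is not a pole of $f_t$ for $t\in I_l$. The same choice works for all nearby paths. On $I_l$, the $k$-th pole above or below $u_l$ is a continuous function of $f_t$ with values in $[-\infty,\infty]$. We transfer labels from $I_l$ to $I_{l+1}$ by counting the poles between $u_l$ and $u_{l+1}$. This gives the unique continuous ordered labelling $x_i:[0,T]\to[-\infty,\infty]$ of the poles with $x_i(0)=b_i$, and shows that it depends continuously on the path.

Given $s_1<\kappa(f)$, apply this and Theorem \ref{TFlow} to $f-(s_1+1)z$ with $T=1$. By (\ref{Affine}) and (\ref{Invert}), we obtain $(\X^f,Y^f)$ on $(-\infty,s_1]$, its continuity in $f$, and part (b). The symmetries of Section \ref{S2} extend to all profiles by continuity.

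\step2 Fix $t_0>0$. For finite approximations of $f$, the supremum of $S(f^n_t)+|f_t^n(\im)|$ over $[t_0,T]$ is tight. Suppose that it is at most $M$, and take $k_0$ large. We apply Lemma \ref{LCross} at the successive hitting times of dyadic levels by $|x_i^n|$. Outside an event of probability $C2^{-k_0}$, the first passage in each direction between $\{|u|\le2^{k_0}\}$ and $\{|u|\ge2^{k_1}\}$ takes time at least $\sum_{k_0\le k<k_1}c/k$. This exceeds $T$ if $k_1$ is large. Let $n$, then $k_0$, then $M$ tend to infinity. We find that, almost surely, $x_i$ does not take both finite and infinite values on $[t_0,T]$. This proves (a).

\step3 If $f$ has infinitely many poles, then (c) follows from (a) and (b). Otherwise, $f\notin\cP_0$ is the sum of a finite profile and a polynomial of degree two or three, and so $\kappa(f)=\infty$. Then $W_t$ has linear coefficient zero, while $y\Im W_t(\im y)\to\infty$ by (\ref{Growth}) and (\ref{Infinity}). Hence $W_t$ has infinitely many poles. \qed

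\section{Local limits}\label{S6}

\subsection{Proof of Theorem \ref{TAll}}
Write $\omega(E+\im\eta)=u+\im\ell$, so that $\ell=t/\eta$, and define the finite profile
$$f(z)=\frac{u+\ell z-E}\eta+\sum_j\frac\ell{u+\ell z-b_j}.$$
Then $f(\im)=\im$, $|f'(\im)|=K$, and $\X^f(0)$ has the law of $(\lambda(t)-E)/\eta$. If $K$ is bounded, these profiles are precompact, and all their limits have $\kappa\ge1$. So the first part of (b) follows from Theorem \ref{TLine}. Conversely, a profile with $f(\im)=\im$ is a limit of finite profiles (\ref{Finite}) with the same property, as we may adjust their affine parts. Each of these arises above from $t=1/\kappa$ and $E=-c/\kappa$. This proves (b).

Now suppose that $K\to\infty$. We compare $f$ with $\tilde f(z)=m/z+(m+1)z$, where the integer $m$ satisfies $K\le2m+1\le K+2$. Note that $\tilde f(\im)=\im$ and $|\tilde f'(\im)|=2m+1$. The points $(m+1)^{-1/2}\X_i^{\tilde f}(0)$ form the Gaussian $\beta$-ensemble, with density proportional to $\prod_{i<j}|\lambda_i-\lambda_j|^\beta e^{-\beta\sum\lambda_i^2/4}$. By \cite{VV}, this ensemble multiplied by $2\sqrt m$ converges to $\mathrm{Sine}_\beta$ with density $1/(2\pi)$. So (a) holds for $\tilde f$, and it remains to couple the finite flows $Y=Y^f$ and $\tilde Y=Y^{\tilde f}$. From now on $\eta$ has the meaning of Section \ref{S4}, and
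$$R=K^{1/300},\qquad\Lambda=R^{1/200},\qquad L=R^2,\qquad\alpha=1,\qquad\eta=\Lambda^2-s\quad\text{for }s\in[\Lambda^2-R,0].$$

\step1 We claim that, with probability tending to one, both $Y$ and $\tilde Y$ satisfy
\begin{equation}\label{BulkLL}
|Y_s(z)+\im|\le\Lambda/\Im z\qquad\text{for all }s\in[-R,0]\text{ and }z\in\HH_{R^{73}} .
\end{equation}
Fix $s$. The flow from $f(w)-(s+1)w$ has $W_1=-Y_s$, and its $\omega_1$ inverts $w\mapsto f(w)-sw$. By (\ref{Bounds}), $|f''|\le CK$ near $\im$. So Rouch\'e's theorem gives $|\omega_1-\im|\le CK^{-3/4}$ on $\HH_{2K^{1/4}}$. We apply Proposition \ref{PLocal}, with $2K$ in place of $R$ and a small $\epsilon$, to segments ending at height $K^{1/4}$. This gives (\ref{BulkLL}) with $\Lambda/2$ at each fixed $(s,z)$, with probability $1-O(K^{-A})$. We take a union bound over a polynomially fine net, and fill in using (\ref{Pick}) in space and Lemma \ref{LShort} in time. The same argument applies to $\tilde Y$.

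Suppose that (\ref{BulkLL}) holds for both flows at time $s$. Then $\Sigma_1\le C$, and Cauchy's estimate gives
$$\sum_i\sfp(y_i)^2=\frac{\Re\tilde Y_s'(\im\eta)}2-\frac{\Im\tilde Y_s(\im\eta)}{2\eta}=\frac{1+O(1/\Lambda)}{2\eta},$$
and likewise for $x$. Hence $\sum\psi(y_i)^2\ge1/(3\eta)$ and $\Sigma_2\ge2/(3\eta)$. By (\ref{Height}), we have $\int_{-\rho}^\rho|\Theta|\le C\rho\Lambda\log R$ for $2\le\rho\le R^6$, and $|\Theta(u)|\le C\Lambda(1+u^2)$ everywhere. So $\int|\Theta|\psi\le\Lambda^2$ and $L^2\int|\Theta|\sfr^2\le\Lambda^2/L$. With (\ref{EBound}), we conclude that
\begin{equation}\label{BulkR}
\mathcal R\le C\Lambda D/\eta^2+C\Lambda^2/R^2 .
\end{equation}

\step2 Run the flows independently until $\eta=R$. Then choose the labels so that the current value $\sfm_0$ of $\sfm$ satisfies $|\sfm_0|\le\pi$. If (\ref{BulkLL}) holds, then $|\Delta-\Theta|\le C\Lambda^2$, and so $D\le C\Lambda^2$ at this time. We remove $\sfm_0$ by a weak drift. Put $\theta=2\sfm_0/\log R$ and
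$$v_i=\frac{\theta\,\psi(y_i)\,{\bf 1}\{\eta\ge R^{1/2}\}}{\eta\max\big(\sum_j\psi(y_j)^2,\,1/(3\eta)\big)}.$$
Then $\int\sum v_i^2\,ds\le C/\log R$. Let $\tilde B_i$ be the Brownian motions that drive $y$. By Girsanov's theorem there is a measure $\mathbb Q$, at total variation distance $o(1)$ from the original one, under which the processes $B_i=\tilde B_i-\sigma^{-1}\int v_i\,ds$ are independent Brownian motions. We drive $x$ by the $B_i$ and work under $\mathbb Q$. Thus $Y$ has its correct law, $\tilde Y$ has it up to $o(1)$, and Proposition \ref{PCouple} applies with the additional drifts $v_i$.

Let $\tau$ be the first time at which the bound in (\ref{BulkLL}) fails for one of the flows, or $D\ge\Lambda^3$. Before $\tau$, and while $\eta\ge R^{1/2}$, the drifts add $-\theta/\eta$ to the drift of $\sfm$ and at most $|\theta|/\eta$ to that of $D$. These terms integrate to $-\sfm_0$ and $|\sfm_0|$. Also $\int\Lambda\eta^{-2}ds\le1/\Lambda$. So (\ref{Main}) and (\ref{BulkR}) give $\E D_{0\wedge\tau}\le C\Lambda^2$ on the event that (\ref{BulkLL}) holds initially. Hence $\mathbb Q(\tau\le0)\to0$.

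\step3 For $\eta\in[R^{1/4},R^{1/2}]$, the initial value $\sfm_0$ has been cancelled. By (\ref{Main}) and (\ref{BulkR}),
$$\E\big[|\sfm|{\bf 1}_{s<\tau}\big]\le C\Lambda^4/\eta+C\Lambda^2/R+C\Lambda^3\eta^{-1/2}\le C\Lambda^3R^{-1/8}.$$
In this range, $g(s)=\E[D_s{\bf 1}_{s<\tau}]$ therefore satisfies
$$dg\le\Big[\Big(\frac{C\Lambda}{\eta^2}-\frac1{6\eta}\Big)g+\frac{C\Lambda^3R^{-1/8}}\eta\Big]ds .$$
Since $g\le\Lambda^3$, we get $g\le C\Lambda^3R^{-1/24}$ when $\eta=R^{1/4}$. After that time we drop the dissipative term, and find that the same bound holds at $s=0$, where $\eta=\Lambda^2$. For a smooth compactly supported $\varphi$, at time $0$,
$$\Big|\sum_i\varphi(x_i)-\sum_i\varphi(y_i)\Big|\le\int|\varphi'||\Delta|\le C_\varphi\Lambda^2D .$$
As $\Lambda^5R^{-1/24}\to0$, the right side tends to zero in probability. This proves (a). \qed

\subsection{Proofs of Theorem \ref{TEdge} and Corollary \ref{CLong}}
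\begin{proof}[Proof of Theorem \ref{TEdge}]
The process in (\ref{EdgeScale}) is $\X^f$ for the finite profile
$$f(z)=\sum_j\frac{a_j^3z^2}{1+a_jz}=\Big(\sum_ja_j^3\Big)z^2-\sum_j\frac{a_j^4z^3}{1+a_jz},$$
marked at $0$. In (a) we have $a_j\le j^{-1/3}$. So the set of parameters with $\gamma+\sum a_j^3=1$ is compact under pointwise convergence of $a$, and on it $f_{\gamma,a}$ is continuous and $\kappa(f_{\gamma,a})\ge1$. Theorem \ref{TLine} gives convergence when each $a_j$ converges. By Theorem \ref{TLine}(b), the law of the limit determines the poles $-1/a_j^*$, and this gives the converse.

In (b) the norms $\|f\|$ are bounded, and there are no poles in $(-1,1)$. Any limit is analytic near $0$, with expansion $\gamma z^2-\delta z^3+O(z^4)$ and $|\gamma|+\delta=1$. It therefore has positive imaginary part somewhere in $\HH$, so that $\kappa>0$. All limits are free of poles if and only if $\max|a_j|\to0$. In that case they equal $\gamma z^2-\delta z^3$ by (\ref{General}). Again Theorem \ref{TLine}(b) shows that the law of the ensemble detects poles.
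\end{proof}

\begin{proof}[Proof of Corollary \ref{CLong}]
For (a), use (\ref{Affine}) with $u=b$, $\ell=T^{-1/2}$ and $s_0=E=0$. Then $\hat f\to m/z$, and moving the mark of $\hat f$ to $1$ shifts the labels by $k$. The limit is thus $\X^{m/z}(-r)=r\lambda(1/r)$, where $\lambda$ has $m$ particles started from zero. It has the law of $\lambda$, because $e^{-r/2}\lambda(e^r)$ is a stationary reversible diffusion.

For (b), take $\ell=1$, $s_0=\pm T$, $u=s_0/2$ and $E=-u^2$. Then $\hat f(z)=z^2+\sum(z+u-b_j)^{-1}\to z^2$. Moving the mark to $0$ does not change the labels if $s_0=T$, and shifts them by $J$ if $s_0=-T$.
\end{proof}

\subsection{Proof of Proposition \ref{PTwo}}
For $\beta=2$, the process (\ref{DBM}) is determinantal \cite[Proposition 2.1]{KT}. Let $f\in\cP_0$ and $F'=f$. After the change of variables in Definition \ref{DFlow}, a transposition and a gauge transformation, the kernel given there becomes the following kernel for $\X^f$:
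$$-\frac{{\bf 1}\{t>s\}}{\sqrt{2\pi(t-s)}}e^{-\frac{(x-y)^2}{2(t-s)}}+\frac1{(2\pi\im)^2}\int dz\oint dw\,\frac{e^{F(z)-sz^2/2-xz}}{e^{F(w)-tw^2/2-yw}}\,\frac1{z-w}.$$
Here $w$ encircles the poles of $f$, and $z$ runs upward to the right of $w$. We apply this to
$$f^n(z)=\frac{2^{-3/2}z^2}{1+z/\rho}+\sum_{j\le n}\frac{\mathsf b_j}{\sqrt2+\mathsf b_jz},\qquad\rho=\sqrt2\,n^{1/3},$$
with $F(0)=0$. Deform the contours to the rays from $0$ with angles $\vartheta=\pm\pi/3$ for $z$, and $\vartheta=\pm4\pi/5$ for $w$. At $re^{\im\vartheta}$, the first term of $f^n$ contributes
$$2^{-3/2}r^2\,\frac{\cos3\vartheta+(r/\rho)\cos2\vartheta}{|1+re^{\im\vartheta}/\rho|^2}$$
to $\partial_r\Re F$. This gives a factor $e^{-c\min(r^3,\rho r^2)}$ on each contour, while the other terms give at most $e^{C(1+r^2)}$. By dominated convergence the kernels converge locally uniformly to the one with $e^{F(\sqrt2\zeta)}=e^{\zeta^3/3}\prod_j(1+\mathsf b_j\zeta)$. In the coordinates $\sqrt2x+s^2$, and up to a gauge transformation, this is the kernel that defines $\mathcal A^{0,\mathsf b,0}$, see \cite[Section 1.2]{CDDF}. Both ensembles are continuous and labelled from the top, so their laws agree. \qed

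\section{Eternal flows}\label{S7}

In this section we prove Theorem \ref{TEternal}. As in the ergodic method of \cite{OV}, we condition on the remote past. The main point is that the profile seen from there stays in a compact set.

\step1 Let $f$ be as in (\ref{Extreme}), so that $\kappa(f)=\infty$. By Theorem \ref{TFlow} and the symmetries of Section \ref{S2}, $Y^f$ is a Dyson flow on $\R$ with $\kappa(Y^f_s)=0$. The profile $f$ is a limit of finite profiles with no poles above the mark $v$, so $\X^f_0\equiv+\infty$. By Theorem \ref{TLine}(a)--(c), the curves with $i\ge1$ are real-valued. Together with (\ref{Affine}), this proves the converse statement.

\step2 Let $Y$ be an eternal flow with a largest pole. By Theorem \ref{TFlow}, $0\le\kappa(Y_s)\le1/T$ for every $T$. So $-Y_s$ is a Pick function with linear coefficient zero.

Next, $Y_s$ has infinitely many poles. Indeed, suppose that it has $m<\infty$. By Theorem \ref{TLine}(c), $Y_{s-T}$ is then a finite profile with $m$ poles. Given such a $Y_{s-T}$, the mean of the poles of $Y_s$ is Gaussian with variance $\sigma^2T/m$. Letting $T\to\infty$, we see that the event that $Y_s$ has $m$ poles with mean in a given bounded set has probability zero.

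\step3 Fix $T\ge1$, and let $x_1\ge x_2\ge\cdots$ be the poles of $g=Y_{-T}$. Define $u>x_1$ and $\ell>0$ by $\sum(u-x_j)^{-2}=1/T$ and $\sum(u-x_j)^{-3}=\ell^{-3}$. Put
$$a_j=\frac\ell{u-x_j},\qquad\varrho=\frac\ell T,\qquad v=\frac uT,\qquad E=u+Tg(u).$$
Then $\sum a_j^3=1$, and
\begin{equation}\label{Past}
\Pi_{1/T}g(z)=E+\varrho^{-1}f_{0,a}\Big(\frac{z-v}\varrho\Big),\qquad Y_0(z)=\frac zT-v+\varrho\,\hat Y\big(\varrho(z-E)\big),
\end{equation}
where, given $g$, the function $\hat Y$ has the law of $Y_0^{f_{0,a}}$. For finite $g$ this follows from Definition \ref{DFlow}. The general case follows by truncating $g$ and using Theorems \ref{TFlow} and \ref{TLine}.

We claim that $(\log\varrho,E,v)$ is tight as $T\to\infty$. Let $X$ and $\hat X$ be the largest poles of $Y_0$ and $\hat Y$, so that $X=E+\hat X/\varrho$. The functions
$$N(y)=-y\Im Y_0(X+\im y),\qquad\hat N(y)=-y\Im\hat Y(\hat X+\im y)$$
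are nondecreasing, and $N(y)=\hat N(\varrho y)-y^2/T$. The function $N$ does not depend on $T$, and it tends to infinity by Step 2.

The law of $(\hat Y,\hat X)$ is a mixture of the laws of $(Y^f_0,\X_1^f(0))$, where $f=f_{\gamma,a}$ and $\gamma+\sum a_j^3=1$. By Theorem \ref{TLine}, these laws form a compact set of measures on $\cP\times\R$. So $\hat Y$, $\hat X$ and $\hat N(1)$ are tight. Under each of these laws $\hat N(y)\to\infty$ almost surely, because $Y^f_0$ has infinitely many poles or a negative linear coefficient. By compactness and monotonicity, $\hat N(y)\to\infty$ in probability, uniformly in $T$.

If $\varrho\ge A$, then $\hat N(A)\le N(1)+1$. If $\varrho\le1/A$, then $N(A)\le\hat N(1)$. Both events are unlikely for large $A$, so $\log\varrho$ is tight. Then $E=X-\hat X/\varrho$ is tight. Evaluating the second identity in (\ref{Past}) at $z=\im$ shows that $v$ is tight.

\step4 The process $F_t=\Pi_tY_{-1/t}$, $t>0$, is a Dyson flow with $\kappa(F_t)=1/t$. By Step 3, along a subsequence $F_{1/T}$ converges in law to a random profile $f$ of the form $E+f_{\gamma,a}(z-v)$, with $(\gamma,a)\ne0$. In particular $\kappa(f)>0$. Applying Theorem \ref{TFlow} to $(F_{1/T+t})_{t\ge0}$ shows that $(F_t)_{t>0}$ has the law of the flow from $f$. Since $\kappa(F_t)=1/t$, we must have $\kappa(f)=\infty$, and so $f$ is as in (\ref{Extreme}).

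By (\ref{Invert}), $Y$ has the law of the corresponding mixture of the $Y^f$ at negative times. By the Markov property, it has this law on all of $\R$. Finally, $f=\lim_{t\to0}\Pi_tY^f_{-1/t}$ is a function of the path, so the mixing measure is unique. \qed

\end{document}
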